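\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Gs}{\mathscr{G}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\bfseries\boldmath On the absence of invariant circles for $C^{2}$-generic twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
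We prove that a $C^{2}$-generic exact area preserving twist map of the cylinder has no homotopically nontrivial invariant circle. By a theorem of Herman this is false in class $C^{3}$. No closeness to an integrable map is assumed: every twist map loses all of its invariant circles under a suitable perturbation which is arbitrarily small in $C^{r}$, $r<1+3/\sqrt{7}$. For $r<5/2$ we remove simultaneously all circles whose rotation number is rational or of Roth type. The perturbation is a Gaussian random potential. The main ingredient is a bound on how evenly the iterates of an interval can be spread over an invariant circle, which we derive from Wegner estimates for the second variation of the action.
\end{abstract}

\section{Introduction}

We study the exact area preserving twist maps $T_{h}\colon(x,y)\mapsto(x',y')$ of the cylinder $\T\times\R$, $\T=\R/\Z$, given by
\begin{equation}\label{twist}
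  y=-\partial_{1}h(x,x'),\qquad y'=\partial_{2}h(x,x').
\end{equation}
The generating function $h$ is taken from $\Gs=\bigcup_{\tau>0}\Gs_{\tau}$, where
\[
  \Gs_{\tau}=\{h\in C^{3}(\R^{2}) : h(x+1,x'+1)=h(x,x'),\ \partial_{1}\partial_{2}h\le-\tau\},
\]
so that $T_{h}$ is a $C^{2}$-diffeomorphism. An \emph{invariant circle} is a homotopically nontrivial simple closed curve which $T_{h}$ maps onto itself. Such circles are the obstructions to transport from one end of the cylinder to the other.

Our goal is to decide in which smoothness classes $C^{k}$ invariant circles can be a robust feature of a twist map. For $k\ge3$ they can, by Moser's twist theorem \cite{Moser} as sharpened by Herman \cite{Herman2}. In class $C^{1}$ the situation is the opposite: Takens \cite{Takens} showed that Moser's theorem fails, and Bonatti and Crovisier \cite{BC} proved that a generic area preserving diffeomorphism of a closed surface is transitive. We settle the remaining case $k=2$. It suffices to perturb by potentials, that is, to replace $h$ by
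\[
  h_{V}(x,x')=h(x,x')+V(x),\qquad V\colon\T\to\R.
\]
The map $T_{h_{V}}$ is the shear $(x,y)\mapsto(x,y+V'(x))$ followed by $T_{h}$. Hence a potential which is small in $C^{r+1}$ corresponds to a shear which is $C^{r}$-close to the identity. Let
\[
  r_{0}=1+3/\sqrt{7}=2.133\ldots
\]

\begin{thm}\label{thm:all}
Let $h\in\Gs$, $2\le r<r_{0}$, and $\ep>0$. Then there is a potential $V$ with $\|V\|_{C^{r+1}}<\ep$ so that $T_{h_{V}}$ has no invariant circle.
\end{thm}

We give $\Gs_{\tau}$ the topology of $C^{3}$-convergence on compact sets, which is the $C^{2}$-topology for the maps. It makes $\Gs_{\tau}$ a Baire space.

\begin{cor}\label{cor:generic}
\begin{enumerate}[label=(\roman*)]
\item For any $\tau>0$, the functions $h\in\Gs_{\tau}$ for which $T_{h}$ has no invariant circle form a dense $G_{\delta}$-set.
\item The potentials $U\in C^{3}(\T)$ for which the standard map
\[
  (x,y)\mapsto(x+y+U'(x),\,y+U'(x))
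\]
has no invariant circle form an open and dense set.
\end{enumerate}
\end{cor}

\begin{rem}
Both statements become false with one more derivative, since circles of constant type persist under $C^{3}$-small perturbations of an integrable twist map \cite[Chapter~V]{Herman2}. We do not claim that the exponent $r_{0}$ is optimal.
\end{rem}

Smoother perturbations suffice if a null set of rotation numbers is left aside. A number $\omega$ is of \emph{Roth type} if $\inf_{j\ge1}j^{1+\ep}\operatorname{dist}(j\omega,\Z)>0$ for every $\ep>0$. Almost all real numbers, and all numbers of constant type, have this property.

\begin{thm}\label{thm:roth}
Let $h\in\Gs$, $2\le r<5/2$, and $\ep>0$. Then there is a potential $V$ with $\|V\|_{C^{r+1}}<\ep$ so that $T_{h_{V}}$ has no invariant circle whose rotation number is rational or of Roth type.
\end{thm}

\emph{Method of proof.}
Far from integrable maps there is no normal form, and an invariant circle is only known to be a Lipschitz graph. We therefore choose the perturbation at random. For $2<r<5/2$ let $\Pb$ be the law of
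\begin{equation}\label{gauss}
  V(x)=\sum_{k\ge0}(1+k)^{-r-3/2}\,(a_{k}\cos2\pi kx+b_{k}\sin2\pi kx),
\end{equation}
where the $a_{k},b_{k}$ are independent standard Gaussian variables. Almost surely, $V$ is of class $C^{r'+1}$ for all $r'<r$. Theorems~\ref{thm:all} and~\ref{thm:roth} are consequences of the following result.

\begin{thm}\label{thm:random}
Let $h\in\Gs$ and $2<r<5/2$. Then for $\Pb$-almost every $V$ the following holds.
\begin{enumerate}[label=(\roman*)]
\item On any invariant circle, $T_{h_{V}}$ is minimal and its rotation number is not of Roth type.
\item If $r<r_{0}$, then $T_{h_{V}}$ has no invariant circle.
\end{enumerate}
\end{thm}

The exponent $5/2$ arises as follows. The second variation of the action along an orbit segment of length $n$ is a Jacobi operator. On an invariant circle its least eigenvalue is nonnegative and typically of order $n^{-2}$. If the points of the segment are $1/n$ apart, the random potential moves this eigenvalue by about $n^{1/2-r}$ without moving the segment. For $r<5/2$ the two facts are hardly compatible. In Section~\ref{s:spectral} we turn this into estimates which hold for all orbits at once. In Section~\ref{s:intervals} we obtain two restrictions on the iterates of an interval of an invariant circle: they cannot shrink strongly in both time directions, and not too many of them can be well separated. Section~\ref{s:proofs} shows that for $r<r_{0}$ no minimal circle homeomorphism obeys both.

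\emph{Related results.}
Herman \cite[Chapter~II]{Herman1} destroyed all invariant circles of the \emph{integrable} twist map by perturbations small in $C^{2-\ep}$, and a circle of prescribed rotation number by perturbations small in $C^{3-\ep}$. Versions with analytic perturbations are due to Wang \cite{Wang1,Wang2}. Whether the exponent $2-\ep$ can be raised, even for this one map, is recorded as an open question by Sorrentino and Wang \cite{SW}. For an \emph{arbitrary} twist map, Mather \cite{Mather2} removed a circle with a prescribed Liouville rotation number by a $C^{\infty}$-small perturbation; see also \cite{CC,Forni}. Generic properties of Aubry sets of twist maps are the subject of \cite{Aubry}. We know of no earlier result which removes all invariant circles of an arbitrary twist map in a topology finer than $C^{1}$.

Several of our tools are borrowed. Positivity of the second variation is the basis of the converse KAM criteria in \cite{MP,Mather1}. The proof of Theorem~\ref{thm:pinch} combines a bump in the potential, as in \cite{Mather2}, with a count of barrier functions in the spirit of Cheng and Yan \cite{CY}. Lemma~\ref{lem:select} combines Wegner's argument \cite{Wegner} with that of the isolation lemma of discrete optimization \cite{BV,MVV}. The test vector in Lemma~\ref{lem:tube} comes from the relation between volume growth and the bottom of the spectrum \cite{Brooks}.

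\emph{Notation.}
Functions on $\T$ are identified with periodic functions on $\R$. Intervals are open unless written otherwise, and $|J|$ is the length of $J$. Disjointness and distance of intervals refer to their projections to $\T$. A \emph{window} is a finite nonempty set of consecutive integers. We write $C,c$ for positive constants which may depend on $h$, $r$, the exponents fixed in the statement at hand, and on $V$ and the invariant circle when these are given. They never depend on the scales $n,m,d$. The Cameron--Martin space of $\Pb$ is denoted by $\Hc$. It is the Sobolev space $H^{r+3/2}(\T)$; see Appendix~\ref{a:gauss}.

\section{Spectral theory}\label{s:spectral}

In this section we estimate the lowest eigenvalues of the second variation along certain paths. From now on $h\in\Gs$ and $2<r<5/2$ are fixed, and $V\in C^{3}(\T)$.

\subsection{Setup}

A \emph{path} is a finite real sequence $z=(z_{a},\dots,z_{b})$. The indices $a<i<b$ are called \emph{interior}. The action of $z$ and its partial derivatives at the interior indices are
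\[
  \Ac_{V}(z)=\sum_{i=a}^{b-1}h_{V}(z_{i},z_{i+1}),\qquad
  F_{i}(z)=\partial_{2}h(z_{i-1},z_{i})+\partial_{1}h(z_{i},z_{i+1})+V'(z_{i}).
\]
The differential of $F=(F_{i})$ is the Jacobi operator $H(z)=H_{V}(z)$,
\[
  (H(z)v)_{i}=-\beta_{i-1}v_{i-1}+\gamma_{i}v_{i}-\beta_{i}v_{i+1},
\]
where $\beta_{i}=-\partial_{1}\partial_{2}h(z_{i},z_{i+1})\ge c$ and
$\gamma_{i}=\partial_{2}^{2}h(z_{i-1},z_{i})+\partial_{1}^{2}h(z_{i},z_{i+1})+V''(z_{i})$.
For two paths, the Jacobi operator $H(z,z')=\int_{0}^{1}H(z+s(z'-z))\,ds$ satisfies
\begin{equation}\label{mean}
  F(z')-F(z)=H(z,z')(z'-z).
\end{equation}
Inequalities between Jacobi operators refer to their quadratic forms on vectors with $v_{a}=v_{b}=0$. For a nonempty set $G$ of interior indices put
\[
  \lm(H,G)=\inf\Bigl\{\langle Hv,v\rangle : \operatorname{supp}v\subset[\min G,\max G],\ \sum_{i\in G}v_{i}^{2}=1\Bigr\}.
\]
If $G$ is a window, this is the least eigenvalue of the principal submatrix of $H$ on $G$.

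An invariant circle of $T_{h_{V}}$ is the graph of a Lipschitz function $\psi$, and the dynamics on it lifts to an increasing bi-Lipschitz map $g\colon\R\to\R$ with $g(x+1)=g(x)+1$. Let $u$ be a primitive of $\psi$. By Lemma~\ref{lem:calib}, there are a constant $\alpha$ and a function $E$ so that for every path
\begin{equation}\label{calib}
  \Ac_{V}(z)=\sum_{i=a}^{b-1}E(z_{i},z_{i+1})+u(z_{b})-u(z_{a})+(b-a)\alpha,
\end{equation}
and
\begin{equation}\label{excess}
  c\,(x'-g(x))^{2}\le E(x,x')\le C\,(x'-g(x))^{2},
\end{equation}
the upper bound being valid for $|x'-g(x)|\le1$. An \emph{orbit} is a path $x$ with $x_{i+1}=g(x_{i})$. It minimizes the action among paths with the same endpoints, so $F(x)=0$ and $H(x)\ge0$.

An index $i$ is \emph{$d$-isolated} for the path $z$ if, in $\T$, the point $z_{i}$ has distance at least $d$ from every $z_{j}$ with $j\ne i$. At isolated indices one can change $H(z)$ without changing $\Ac_{V}(z)$ or $F(z)$. Fix a smooth function $\chi\ge0$ with support in $(-1/2,1/2)$ and $\chi(s)=s^{2}/2$ for $|s|\le1/4$. For $0<d\le1$ we view $\chi((\cdot-p)/d)$ as a function on $\T$.

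\begin{lem}\label{lem:well}
There is $c_{0}>0$, depending only on $r$ and $\chi$, with the following property. If $0<d\le1$ and $G$ is a nonempty set of $d$-isolated interior indices of $z$, then
\[
  \Lm=\sigma d^{2}\sum_{i\in G}\chi\Bigl(\frac{\cdot-z_{i}}{d}\Bigr),\qquad \sigma=c_{0}\,d^{r-1}(\#G)^{-1/2},
\]
satisfies $\Lm\ge0$ and $\|\Lm\|_{\Hc}\le1$. Moreover, $\Lm$ and $\Lm'$ vanish at all points of $z$, and
\[
  H_{V+t\Lm}(z)=H_{V}(z)+t\sigma\mathbf{1}_{G},\qquad t\in\R.
\]
\end{lem}

\begin{proof}
The summands have disjoint supports. Hence the sum has $L^{2}$-norm at most $C(d\,\#G)^{1/2}$ and $H^{4}$-norm at most $C(d\,\#G)^{1/2}d^{-4}$. By interpolation its norm in $H^{r+3/2}$ is at most $C(\#G)^{1/2}d^{-r-1}$. The other claims are clear from the definition.
\end{proof}

\subsection{Wegner estimates}

We use two families of paths, each described by polynomially many data. Given integers $n,B\ge1$, let
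\[
  \Gamma=n^{-B}\Z\cap[-n^{2},n^{2}].
\]
All paths in this subsection have the form $z=(z_{0},\dots,z_{l})$ with $2\le l\le n$.

The \emph{grid minimizer} with endpoints $z_{0},z_{l}\in\Gamma$ is the path of least action among the paths in $\Gamma$ with these endpoints. If there are several, we take the lexicographically first.

The \emph{rounded orbit} with initial points $z_{0},z_{1}\in\Gamma$ is defined recursively. One solves $F_{i}=0$ for the $(i+1)$-st entry, which is uniquely possible by the twist condition, and rounds the solution down to $n^{-B}\Z$ to get $z_{i+1}$.

\begin{lem}\label{lem:grid}
For any integers $K,B\ge1$ there is $k$ so that almost surely the following holds for all large $n$. If $z$ is a grid minimizer all of whose indices are $n^{-K}$-isolated, and $G_{1},\dots,G_{k}$ are disjoint windows of interior indices, then
\[
  \max_{1\le j\le k}|\lm(H_{V}(z),G_{j})|>n^{-2K-5}.
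\]
\end{lem}

\begin{proof}
Fix $n$, $l$, the endpoints, and the windows. Let $\Zc$ be the set of paths in $\Gamma$ with these endpoints all of whose indices are $n^{-K}$-isolated. For $n$ large, $\#\Zc\le e^{n^{2}}$. For $z\in\Zc$ let $\Omega_{z}$ be the set of potentials whose grid minimizer is $z$, and let $B_{z}\subset\Omega_{z}$ be the subset where the conclusion fails. Let $\Lm_{z,j}$ be the function of Lemma~\ref{lem:well} for $G_{j}$ and $d=n^{-K}$. The corresponding constant satisfies $\sigma_{j}\ge c_{0}n^{-2K-1}$.

Adding $\sum_{j}t_{j}\Lm_{z,j}$ with all $t_{j}\ge0$ to the potential leaves the action of $z$ unchanged and decreases the action of no path. Hence it maps $\Omega_{z}$ into itself. For any real $t_{j}$ it changes $\lm(H_{V}(z),G_{j})$ by exactly $t_{j}\sigma_{j}$. So Lemma~\ref{lem:select}~(ii) applies with $\ep=2n^{-4}/c_{0}$ and bounds the probability of failure by $C_{k}n^{-3k}$. The data fixed at the beginning can be chosen in at most $9n^{2B+5+2k}$ ways. For $k=2B+7$ the claim follows from the Borel--Cantelli lemma.
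\end{proof}

Suppose a path $z$ has at least $km$ interior indices which are $d$-isolated. We then denote by $G_{1}(z)$ the set of the first $m$ of them, by $G_{2}(z)$ the set of the next $m$, and so on.

\begin{lem}\label{lem:rounded}
For any integer $B\ge1$ and any $\delta>0$ there is $k$ so that almost surely the following holds for all large $n$. If $m\ge1$, $d\in\Gamma\cap(0,1]$, and $z$ is a rounded orbit with at least $km$ interior $d$-isolated indices, then for some $1\le j\le k$
\[
  \lm(H_{V}(z),G_{j}(z))\notin\bigl[0,\ n^{-\delta}d^{r-1}m^{-1/2}\bigr].
\]
\end{lem}

\begin{proof}
Fix $n,l,m,d,z_{0},z_{1}$. Let $\Zc$ be the countable set of paths in $n^{-B}\Z$ with these initial points which have at least $km$ interior $d$-isolated indices. For $z\in\Zc$ let $\Omega_{z}$ be the set of potentials whose rounded orbit is $z$, and let $B_{z}\subset\Omega_{z}$ be the subset where the conclusion fails. Let $\Lm_{z,j}$ be the function of Lemma~\ref{lem:well} for $G_{j}(z)$.

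Whether $V$ belongs to $\Omega_{z}$ depends only on the numbers $V'(z_{i})$. Therefore $\Omega_{z}$ is invariant under the addition of $\sum_{j}t_{j}\Lm_{z,j}$ for all real $t_{j}$. As the sets $G_{j}(z)$ have disjoint convex hulls, this addition changes $\lm(H_{V}(z),G_{j}(z))$ by $t_{j}c_{0}d^{r-1}m^{-1/2}$. By Lemma~\ref{lem:select}~(i), the probability of failure is at most $(n^{-\delta}/c_{0})^{k}$. There are at most $9n^{3B+6}$ choices of the data, so it suffices to take $k\delta\ge3B+8$.
\end{proof}

\subsection{Thin tubes}

The next lemma is deterministic. It gives a condition under which an orbit on an invariant circle is followed by a rounded orbit with small eigenvalues.

\begin{lem}\label{lem:tube}
Fix an invariant circle of $T_{h_{V}}$ and integers $A,L\ge1$, and put $B=4A+L+7$. Let $n$ be large, $2\le l\le n$, and let $x,x'$ be orbits indexed by $0,\dots,l$ with $0\le x_{0}<1$ and
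\[
  n^{-2A}\le x_{i}'-x_{i}\le n^{-L-3}\quad(0\le i\le l),\qquad H(x)\ge n^{-L}.
\]
Let $z$ be the rounded orbit whose initial points are $x_{0},x_{1}$ rounded down to $\Gamma$. Then
\begin{enumerate}[label=(\roman*)]
\item $|z_{i}-x_{i}|\le n^{-L-4}$ for all $i$;
\item any set $G$ of $m\ge(\log n)^{2}$ interior indices satisfies
$0\le\lm(H(z),G)\le Cm^{-2}(\log n)^{2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\ell=x'-x$ and $\bar H=H(x,x')$, with off-diagonal coefficients $\bar\beta_{i}$. By \eqref{mean}, $\bar H\ell=0$. Since $h_{V}$ is $C^{3}$, the coefficients of $\bar H$ and $H(x)$ differ by at most $Cn^{-L-3}$, so $\bar H\ge n^{-L}/2$. Consequently, any Jacobi operator $\tilde H$ whose coefficients are within $Cn^{-L-3}$ of those of $\bar H$ satisfies
\begin{equation}\label{compare}
  (1-Cn^{-3})\bar H\le\tilde H\le(1+Cn^{-3})\bar H.
\end{equation}

(i) For $i<j$, the solution of $\tilde Hv=0$ with $v_{i}=0$ and $v_{i+1}=1/\tilde\beta_{i}$ takes at $j$ the value
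\[
  \tilde S(j,i)=\frac{\det\tilde H_{(i,j)}}{\tilde\beta_{i}\cdots\tilde\beta_{j-1}},
\]
where $\tilde H_{(i,j)}$ is the principal submatrix on $\{i+1,\dots,j-1\}$. By \eqref{compare}, $0<\tilde S\le2\bar S$, where $\bar S$ is the same quantity for $\bar H$. The latter can be computed from the solution $\ell$:
\[
  \bar S(j,i)=\ell_{i}\ell_{j}\sum_{\nu=i}^{j-1}\frac{1}{\bar\beta_{\nu}\ell_{\nu}\ell_{\nu+1}}\le Cn^{4A+1}.
\]
We argue by induction. Let $j\ge2$ and suppose that $v=z-x$ satisfies $|v_{i}|\le n^{-L-4}$ for $i<j$. The solution of $F_{j-1}=0$ is a $C^{1}$-function of the two preceding entries, so $|v_{j}|\le Cn^{-L-4}$. Hence the above bounds apply on $\{0,\dots,j\}$ to $\tilde H=H(x,z)$. By \eqref{mean}, $\tilde Hv=F(z)$, and $|F_{i}(z)|\le Cn^{-B}$ for $0<i<j$. Variation of constants gives
\[
  v_{j}=\tilde\beta_{0}v_{1}\tilde S(j,0)-\tilde\beta_{0}v_{0}\tilde S(j,1)-\sum_{0<i<j}F_{i}(z)\tilde S(j,i).
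\]
Thus $|v_{j}|\le Cn^{4A+2-B}\le n^{-L-4}$.

(ii) By (i) and \eqref{compare} we have $0\le H(z)\le2\bar H$, so it remains to bound $\lm(\bar H,G)$. Since $\bar H\ell=0$, summation by parts shows that for $\theta_{0}=\theta_{l}=0$
\begin{equation}\label{ground}
  \langle\bar H(\theta\ell),\theta\ell\rangle=\sum_{i}\bar\beta_{i}\ell_{i}\ell_{i+1}(\theta_{i+1}-\theta_{i})^{2}
  \le C\sum_{i}\ell_{i}^{2}(\theta_{i+1}-\theta_{i})^{2}.
\end{equation}
Here we used that $g$ is Lipschitz. Write $G=\{i_{1}<\dots<i_{m}\}$ and set
\[
  P=\lceil(4A+1)\log n\rceil,\qquad w=\Bigl\lfloor\frac{m}{3P}\Bigr\rfloor,\qquad
  \Sigma_{p}=\sum_{pw<\nu\le m-pw}\ell_{i_{\nu}}^{2}\quad(0\le p\le P).
\]
As $\Sigma_{0}\le n$ and $\Sigma_{P}\ge n^{-4A}$, there is $p<P$ with $\Sigma_{p}\le e\Sigma_{p+1}$. Let $\theta_{0}=0$. Between $i_{\nu}$ and $i_{\nu}+1$, let $\theta$ increase by $1/w$ if $pw<\nu\le(p+1)w$ and decrease by $1/w$ if $m-(p+1)w<\nu\le m-pw$. All other increments are zero. Then $\theta$ is supported in $[i_{1},i_{m}]$, and $\theta_{i_{\nu}}=1$ for every $\nu$ occurring in $\Sigma_{p+1}$. By \eqref{ground},
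\[
  \lm(\bar H,G)\le\frac{C\,\Sigma_{p}}{w^{2}\,\Sigma_{p+1}}\le C\,\frac{(\log n)^{2}}{m^{2}}.\qedhere
\]
\end{proof}

\section{Iterates of intervals}\label{s:intervals}

This section contains the two restrictions on the circle map $g$ from which Theorem~\ref{thm:random} will follow. In both, the exceptional set of potentials does not depend on the circle.

\begin{thm}\label{thm:pinch}
Almost surely, every invariant circle of $T_{h_{V}}$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Let $(r+1)/2<\kappa<2$ and $M\ge1$. Let $J$ be an interval of sufficiently small length $d$, let $n\le d^{-M}$, and suppose that $J,gJ,\dots,g^{n-1}J$ are disjoint. Then $|g^{i}J|\ge d^{\kappa}$ holds for all $0\le i<n$ or for all $-n<i\le0$.
\item The circle map $g$ is minimal.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:spread}
Almost surely, every invariant circle of $T_{h_{V}}$ has the following property. Let $M\ge1$ and $\delta>0$, and let $n$ be sufficiently large. Let $J$ be an interval and $W$ a window with $\#W\le n$ so that the intervals $g^{i}J$, $i\in W$, are disjoint. If $m$ of these intervals have length at least $n^{-M}$ and distance at least $d\in(0,1]$ from all the others, then
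\[
  m^{3/2}d^{\,r-1}\le n^{\delta}.
\]
\end{thm}

It is enough to treat rational $\kappa,\delta$ and integer $M$, so these parameters may be fixed in the proofs. Note also that if $n$ consecutive iterates of an interval are disjoint, then any $n$ consecutive iterates of it are.

\subsection{Proof of Theorem~\ref{thm:pinch}}

(i) Choose $\delta>0$ with $r+1+\delta<2\kappa$. For $D=2^{-j}$, a \emph{datum of scale $D$} consists of a dyadic interval $P\subset(0,1)$ of length $D$, integers $1\le a,b\le D^{-M}$, and four numbers $\xi_{\pm},\eta_{\pm}\in D^{\kappa}\Z$ of modulus at most $D^{-M-1}$. For $x\in P$ let
\[
  \Phi_{V}(x)=\inf\bigl(\Ac_{V}(z)+\eta_{-}z_{-a}-\eta_{+}z_{b}\bigr),
\]
where the infimum runs over the paths $z=(z_{-a},\dots,z_{b})$ with
\begin{equation}\label{admissible}
  z_{0}=x,\qquad z_{i}\notin P+\Z\ \ (i\ne0),\qquad |z_{-a}-\xi_{-}|,\ |z_{b}-\xi_{+}|\le17D^{\kappa}.
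\end{equation}
If $\Lm$ is supported in $P+\Z$, then $\Phi_{V+\Lm}=\Phi_{V}+\Lm$.

Cut $P$ into $k$ equal parts with midpoints $p_{\nu}$, and put $p_{\nu}'=p_{\nu}+D/(4k)$. Call the datum \emph{flat} if $\Phi_{V}$ is finite at these $2k$ points and $|\Phi_{V}(p_{\nu}')-\Phi_{V}(p_{\nu})|\le D^{r+1+\delta}$ for all $\nu$. The functions
\[
  \Lm_{\nu}=c_{0}(D/k)^{r+1}\chi\bigl(k(\cdot-p_{\nu})/D\bigr)
\]
have disjoint supports and, as in Lemma~\ref{lem:well}, norm at most $1$ in $\Hc$. Since $\Lm_{\nu}(p_{\nu}')-\Lm_{\nu}(p_{\nu})=c_{0}(D/k)^{r+1}/32$, Lemma~\ref{lem:select}~(i), with a single set $\Omega_{z}=C^{3}(\T)$, shows that a given datum is flat with probability at most $C_{k}D^{k\delta}$. The number of data is bounded by a power of $1/D$ which does not depend on $k$. Hence we can fix $k$ so that almost surely no datum of sufficiently small scale is flat.

Now suppose that the claim fails for an invariant circle and an interval $J$. Then there are $1\le a,b<n$ with $|g^{-a}J|<d^{\kappa}$ and $|g^{b}J|<d^{\kappa}$. After an integer translation, $J$ contains a dyadic interval $P\subset(0,1)$ of length $D\in(d/4,d/2]$. Choose $\xi_{-},\xi_{+}\in D^{\kappa}\Z$ within $D^{\kappa}$ of $g^{-a}P$ and $g^{b}P$, respectively, and $\eta_{\pm}\in D^{\kappa}\Z$ within $D^{\kappa}$ of $\psi(\xi_{\pm})$. For small $d$ this is a datum of scale $D$.

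Since $u'=\psi$ is Lipschitz, $u(s)-\eta_{\pm}s$ varies by at most $CD^{2\kappa}$ on $|s-\xi_{\pm}|\le17D^{\kappa}$. So by \eqref{calib}, on the paths \eqref{admissible} the quantity to be minimized equals
\[
  \sum_{i}E(z_{i},z_{i+1})+\mathrm{const}+O(D^{2\kappa}),
\]
with a constant independent of $x$. The sum is nonnegative. It vanishes for the orbit through $x$, and this orbit satisfies \eqref{admissible} because $d^{\kappa}\le16D^{\kappa}$. Thus $\Phi_{V}$ is finite and varies by at most $CD^{2\kappa}$ on $P$. For small $d$ the datum is flat, a contradiction.

(ii) A circle homeomorphism which is not minimal either has an interval with pairwise disjoint iterates or is periodic \cite[Chapter~I]{dMvS}. In the first case, (i) applies to a subinterval of small length $d$ with $n=\lfloor d^{-2}\rfloor$. It gives $nd^{\kappa}\le1$, which is absurd as $\kappa<2$.

To exclude the second case, fix integers $q\ge1$ and $p$ and a dyadic interval $P$. For $x\in P$ let $\Phi_{V}(x)$ be the infimum of $\Ac_{V}(z_{0},\dots,z_{q})$ over the paths with $z_{0}=x$, $z_{q}=x+p$, and $z_{i}\notin P+\Z$ for $0<i<q$. Again $\Phi_{V+\Lm}=\Phi_{V}+\Lm$ for $\Lm$ supported in $P+\Z$. By Lemma~\ref{lem:select}~(i) with $k=1$ and $\ep\to0$, almost surely none of these countably many functions is a finite constant. But if $g^{q}=\mathrm{id}+p$ with $q$ minimal and $P$ is short, then $P,\dots,g^{q-1}P$ are disjoint, and \eqref{calib} gives $\Phi_{V}\equiv p\int_{0}^{1}\psi\,dx+q\alpha$. \qed

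\subsection{Proof of Theorem~\ref{thm:spread}}

Put
\[
  K=2M+2,\qquad L=2K+6,\qquad A=K+L+5,\qquad B=4A+L+7.
\]
Let $k_{1}$ be the integer of Lemma~\ref{lem:grid} for $K,B$, and $k_{2}$ the integer of Lemma~\ref{lem:rounded} for $B$ and $\delta/2$. We assume that $V$ satisfies the conclusions of these lemmas and of Theorem~\ref{thm:pinch}. Suppose that $n$ is large and
\begin{equation}\label{contra}
  m^{3/2}d^{\,r-1}>n^{\delta}.
\end{equation}
Then $m\ge n^{2\delta/3}$ and $d\ge n^{-3/2}$. We call the indices of the $m$ intervals in the hypothesis \emph{marked}. The aim is to find two orbits to which Lemma~\ref{lem:tube} applies on a window with at least $cm$ marked indices.

\emph{Step 1: a thin tube.}
Let $i_{0}$ be a median of the marked indices, and choose five disjoint subintervals of $g^{i_{0}}J$ of length $n^{-M-1}$. By Theorem~\ref{thm:pinch}~(i), there is a time direction in which three of them keep length at least $n^{-K}$ for $\#W-1$ steps. Let $g^{i_{0}}J_{1}$ be the middle one of these three. Let $W_{1}$ be the part of $W$ which begins at $i_{0}$ and extends in this direction. It contains at least $m/2$ marked indices, and
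\begin{equation}\label{J1}
  |g^{i}J_{1}|\ge n^{-K},\qquad \operatorname{dist}(g^{i}J_{1},g^{j}J_{1})\ge n^{-K},\qquad i,j\in W_{1},\ i\ne j.
\end{equation}

Let $i_{1}$ be a median of the marked indices in $W_{1}$. The interval $g^{i_{1}}J_{1}$ contains $n^{A-K}$ disjoint intervals of length $n^{-A}$. As before, there is a window $W_{2}\subset W_{1}$, with endpoint $i_{1}$ and with at least $m/4$ marked indices, throughout which at least half of these intervals keep length at least $n^{-2A}$. Going from left to right, collect the latter intervals into groups of $2n+2$. There are at least $n^{A-K-1}/5$ groups. Their convex hulls are disjoint, and so are all iterates of these hulls at the times in $W_{2}$. Hence one of the hulls, call it $g^{i_{1}}J_{2}$, satisfies
\begin{equation}\label{J2}
  n^{-2A}\le|g^{i}J_{2}|\le5n^{K+1-A}\le n^{-L-3},\qquad i\in W_{2}.
\end{equation}
The iterates of the $2n+2$ members of this group are called \emph{pieces}. Denote by $x$ and $x'$ the orbits of the left and right endpoints of $J_{2}$.

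\emph{Step 2: a window on which $H(x)$ is nondegenerate.}
After shifting the indices and translating by an integer, $W_{2}=\{0,\dots,l\}$ and $J_{2}\subset(0,2)$. Take an orbit which has $n+1$ pieces on either side, and round its entries down to $\Gamma$. By \eqref{excess}, the sum of $E$ along the resulting path is at most $Cn^{1-2B}$. By \eqref{calib}, the same bound holds for the grid minimizer $z$ with the same endpoints. Using \eqref{excess} once more,
\[
  |z_{i+1}-g(z_{i})|\le Cn^{1/2-B}<n^{-2A},\qquad 0\le i<l.
\]
Moving a point by less than $n^{-2A}$ lowers the number of pieces lying entirely on a given side of it by at most one. So $z_{i}$ has at least $n-i\ge1$ pieces on either side, and therefore $z_{i}\in g^{i}J_{2}$. By \eqref{J1}, all indices of $z$ are $n^{-K}$-isolated.

Split the interior of $W_{2}$ into $k_{1}$ windows, each with at least $m/(5k_{1})$ marked indices. By Lemma~\ref{lem:grid}, one of them, $W_{3}$, satisfies $|\lm(H(z),W_{3})|>n^{1-L}$. By \eqref{J2}, the coefficients of $H(z)$ and $H(x)$ differ by at most $Cn^{-L-3}$. Since $H(x)\ge0$, we conclude that
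\begin{equation}\label{gap}
  \lm(H(x),W_{3})\ge n^{-L}.
\end{equation}

\emph{Step 3: conclusion.}
Restrict $x$ and $x'$ to the window with interior $W_{3}$. Shift and translate again so that this window starts at $0$ and $0\le x_{0}<1$. By \eqref{J2} and \eqref{gap}, Lemma~\ref{lem:tube} applies. Let $z$ now denote the rounded orbit of that lemma, and choose $d'\in\Gamma\cap[d/3,d/2]$. As $|z_{i}-x_{i}|\le n^{-L-4}\le d/4$, every marked index in $W_{3}$ is $d'$-isolated for $z$. Hence the sets $G_{1}(z),\dots,G_{k_{2}}(z)$ are defined for $d'$ and $m'=\lfloor m/(5k_{1}k_{2})\rfloor$. By Lemma~\ref{lem:tube}~(ii) and \eqref{contra}, for every $j$,
\[
  0\le\lm(H(z),G_{j}(z))\le C\,\frac{(\log n)^{2}}{m^{2}}
  \le C(\log n)^{2}\,n^{-\delta}\,\frac{d^{\,r-1}}{m^{1/2}}
  \le n^{-\delta/2}\,\frac{(d')^{r-1}}{(m')^{1/2}}.
\]
This contradicts Lemma~\ref{lem:rounded}. \qed

\section{Proofs of Theorems~\ref{thm:all}, \ref{thm:roth}, and~\ref{thm:random}}\label{s:proofs}

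Let $V$ satisfy the conclusions of Theorems~\ref{thm:pinch} and~\ref{thm:spread}, and suppose that $T_{h_{V}}$ has an invariant circle. Then $g$ is minimal. So its rotation number $\omega$ is irrational, and the distribution function of its invariant probability measure $\mu$ conjugates $g$ to the rotation by $\omega$.

\begin{proof}[Proof of Theorem~\ref{thm:random} (i)]
Assume that $\omega$ is of Roth type, and fix $\ep>0$ with $9\ep<5/2-r$. For all small $t>0$,
\begin{equation}\label{dioph}
  \operatorname{dist}(j\omega,\Z)>2t\qquad\text{for }0<j\le n(t):=\lfloor t^{-1+\ep}\rfloor.
\end{equation}
In particular, an interval of $\mu$-measure at most $t$ has $n(t)$ consecutive disjoint iterates. It follows that
\begin{equation}\label{holder}
  \mu(J)\ge|J|^{3}\qquad\text{for all sufficiently short intervals }J.
\end{equation}
Indeed, otherwise Theorem~\ref{thm:pinch}~(i) applies with $n=\lfloor|J|^{-2}\rfloor$ and gives $n|J|^{\kappa}\le1$ for some fixed $\kappa<2$.

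Next we find scales at which $\mu$ is doubling on a large set. Let $\phi_{j}$ be the mean of $-\log\mu(P)$ over the $5$-adic intervals $P$ of length $5^{-j}$. By \eqref{holder}, $\phi_{j}\le3j\log5$ for large $j$, so $\phi_{j+1}-\phi_{j}\le7$ for infinitely many $j$. Take such a $j$, sufficiently large, and put $d=5^{-j-1}$. Denote the five children of $P$ by $P_{1},\dots,P_{5}$, from left to right. The difference $\phi_{j+1}-\phi_{j}$ is the mean of the nonnegative numbers $\log(\mu(P)/\mu(P_{\nu}))$. Hence at least half of the intervals $P$ satisfy
\begin{equation}\label{doubling}
  \mu(P_{\nu})\ge e^{-70}\mu(P),\qquad 1\le\nu\le5.
\end{equation}
At most a quarter of all $P$ have $\mu(P)>20d$. By \eqref{holder} and the pigeonhole principle, there are $t\in[d^{3},20d]$ and a family $\mathscr{P}$ of at least $c/(d\log(1/d))$ intervals which satisfy \eqref{doubling} and $t/2<\mu(P)\le t$. Put $n=n(t)$, and note that $d^{-1/2}\le n\le d^{-3}$.

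Choose an interval $J$ at random, with left endpoint distributed according to $\mu$ and, independently, with $\mu(J)$ uniformly distributed in $(0,t)$. Each $g^{i}J$ has the same law as $J$. For $P\in\mathscr{P}$, the probability that $g^{i}J\subset P$ starts in $P_{2}$ and ends in $P_{4}$ equals $\mu(P_{2})\mu(P_{4})/t\ge ct$. So there is an interval $J$ for which this happens, with some $P\in\mathscr{P}$, for
\[
  m\ge c\,n\,t\,\#\mathscr{P}\ge d^{-1+4\ep}
\]
indices $0\le i<n$. For such an index, $g^{i}J$ contains $P_{3}$ and so has length at least $d\ge n^{-2}$. By \eqref{dioph}, no other $g^{l}J$ with $0\le l<n$ meets $P$, so all of them have distance at least $d$ from $g^{i}J$. Theorem~\ref{thm:spread} yields
\[
  d^{\,r-5/2+6\ep}\le m^{3/2}d^{\,r-1}\le n^{\ep}\le d^{-3\ep},
\]
contrary to the choice of $\ep$.
\end{proof}

For general $\omega$ the doubling scales need not match the return times, and we argue differently.

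\begin{proof}[Proof of Theorem~\ref{thm:random} (ii)]
Put $\rho=r-1$, so that $7\rho^{2}<9$. Fix $\ep>0$ with $7\rho^{2}/6+7\ep<3/2$, and let $\kappa=1+\rho/2+\ep$. Then $(r+1)/2<\kappa<2$ and $2\rho/3+2\ep<1$.

Let $q_{j}$ be the denominators of the convergents of $\omega$, and let $I_{j}$ be the arc between $0$ and $g^{q_{j}}(0)$ of $\mu$-measure $\operatorname{dist}(q_{j}\omega,\Z)$. The arcs $g^{i}I_{j}$, $0\le i<q_{j+1}$, and $g^{i}I_{j+1}$, $0\le i<q_{j}$, are disjoint and cover $\T$ up to finitely many points \cite[Chapter~I]{dMvS}. Hence for arbitrarily large $n$ there is an interval $I$ whose iterates $g^{i}I$, $0\le i<n$, are disjoint and have total length at least $1/2$. Those shorter than $1/(4n)$ contribute at most $1/4$. So there are $d\ge1/(8n)$ and a set $G\subset\{0,\dots,n-1\}$ with
\[
  d\le|g^{i}I|<2d\quad(i\in G),\qquad m:=\#G\ge\frac{c}{d\log n}.
\]
No iterate of $I$ contains an interval of length $n^{-1/2}$, for Theorem~\ref{thm:pinch}~(i) would then give $n^{1-\kappa/2}\le1$. Thus
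\begin{equation}\label{nd}
  1/(8d)\le n\le d^{-2}.
\end{equation}

Cut $I$ from left to right into \emph{cells}, ending a cell $J$ as soon as $\max_{i\in G}|g^{i}J|$ reaches $d/10$. The last cell may be incomplete. The number $N$ of cells is at most $20m+1$. We bound $N$ from below and from above.

For $i\in G$, the points of $g^{i}I$ at distance at least $d/5$ from its ends form a segment of length at least $3d/5$. One of the cells $J$ whose image $g^{i}J$ meets this segment has $|g^{i}J|\ge3d/(5N)\ge n^{-3}$, and this image has distance at least $d/10$ from the ends of $g^{i}I$. Some cell arises in this way for at least $m/N$ indices. By Theorem~\ref{thm:spread}, $(m/N)^{3/2}(d/10)^{\rho}\le n^{\ep}$. In view of \eqref{nd}, for large $n$ this gives
\begin{equation}\label{Nlower}
  N\ge d^{-1+2\rho/3+2\ep}.
\end{equation}
In particular, $N$ is large.

On the other hand, every complete cell has an iterate of length $d/10$ at some time in $G$. By Theorem~\ref{thm:pinch}~(i), its iterates have length at least $(d/10)^{\kappa}\ge n^{-3}$ at $n$ consecutive times in $(-n,2n)$. These times include one of the windows $\Z\cap[\nu n',(\nu+1)n')$, where $n'=\lfloor n/2\rfloor$ and $\nu\in\Z$. At most seven such windows lie in $(-n,2n)$, so one of them, $W$, serves at least $(N-1)/7$ cells. Let $J$ be a median of these cells. For every $i\in W$, the interval $g^{i}J$ has distance at least $cNd^{\kappa}$ from the ends of $g^{i}I$, and hence from all other $g^{l}J$ with $l\in W$. By Theorem~\ref{thm:spread},
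\begin{equation}\label{Nupper}
  n^{3/2}(Nd^{\kappa})^{\rho}\le Cn^{\ep}.
\end{equation}
By \eqref{Nlower}, $Nd^{\kappa}\ge d^{7\rho/6+3\ep}$. Inserting this and \eqref{nd} into \eqref{Nupper} and using $3\rho<5$, we get
\[
  d^{-3/2+7\rho^{2}/6+7\ep}\le C.
\]
The exponent is negative and $d\to0$ as $n\to\infty$. This contradiction shows that there is no invariant circle.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:all} and~\ref{thm:roth}]
Apply Theorem~\ref{thm:random} with an exponent in $(r,r_{0})$, respectively in $(r,5/2)$. For the corresponding Gaussian measure the ball $\|V\|_{C^{r+1}}<\ep$ has positive probability; see Appendix~\ref{a:gauss}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
In both cases density follows from Theorem~\ref{thm:all} with $r=2$. By Lemma~\ref{lem:closed}, the set in (i) is a countable intersection of open sets. A standard map commutes with $(x,y)\mapsto(x,y+1)$. So if it has an invariant circle, it has one which meets $\{|y|\le1\}$, and by the same lemma this is a closed condition.
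\end{proof}

\appendix

\section{Facts on invariant circles}

Let $h\in\Gs$. By Birkhoff's theorem \cite[Chapter~I]{Herman1}, any invariant circle of $T_{h}$ is the graph of a Lipschitz function $\psi\colon\T\to\R$. Let $g(x)$ be the value of $x'$ which \eqref{twist} assigns to $(x,\psi(x))$. Since $T_{h}$ is a diffeomorphism, $g$ is an increasing bi-Lipschitz map with $g(x+1)=g(x)+1$, and
\begin{equation}\label{psi}
  \psi(x)=-\partial_{1}h(x,g(x))=\partial_{2}h(g^{-1}(x),x).
\end{equation}
The following two lemmas are standard. We include the short proofs.

\begin{lem}\label{lem:calib}
Let $u'=\psi$. For a suitable constant $\alpha$, the function $E(x,x')=h(x,x')-u(x')+u(x)-\alpha$ satisfies \eqref{excess}.
\end{lem}

\begin{proof}
By \eqref{psi}, the gradient of $E$ vanishes on the graph of $g$. So $E$ is constant there, and we choose $\alpha$ so that this constant is zero. Moreover,
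\[
  \partial_{2}E(x,x')=\int_{x}^{g^{-1}(x')}-\partial_{1}\partial_{2}h(s,x')\,ds.
\]
As $g$ is bi-Lipschitz, the quotient $\partial_{2}E(x,x')/(x'-g(x))$ is bounded below by a positive constant, and it is bounded above for $|x'-g(x)|\le1$. Now integrate in $x'$.
\end{proof}

\begin{lem}\label{lem:closed}
For any $\tau,R>0$, the set of $h\in\Gs_{\tau}$ for which $T_{h}$ has an invariant circle meeting $\{|y|\le R\}$ is closed.
\end{lem}

\begin{proof}
Let $h_{n}\to h$, with circles given by $\psi_{n}$ and $g_{n}$. By \eqref{psi} and the twist condition, $g_{n}(x)-x$ is bounded uniformly in $n$ at a point where $|\psi_{n}(x)|\le R$. It is then uniformly bounded everywhere, since $g_{n}$ lifts a circle homeomorphism. For $x<\tilde x\le x+1$, the twist condition and the monotonicity of $g_{n}$ give
\[
  \partial_{1}h_{n}(x,g_{n}x)-\partial_{1}h_{n}(\tilde x,g_{n}x)
  \le\psi_{n}(\tilde x)-\psi_{n}(x)
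  \le\partial_{2}h_{n}(g_{n}^{-1}x,\tilde x)-\partial_{2}h_{n}(g_{n}^{-1}x,x).
\]
So the $\psi_{n}$ are uniformly bounded and uniformly Lipschitz. The graph of the limit of a convergent subsequence is invariant under $T_{h}$ and meets $\{|y|\le R\}$.
\end{proof}

\section{Facts on Gaussian measures}\label{a:gauss}

We refer to \cite{Bogachev,Kahane} for the following facts. For $r'<r$ the series \eqref{gauss} converges almost surely in $C^{r'+1}(\T)$, and every ball around the origin in this space has positive probability. In particular, $\Pb$ is a Borel measure on $C^{3}(\T)$. Its Cameron--Martin space $\Hc$ consists of the series \eqref{gauss} with square summable coefficients, normed by the $\ell^{2}$-norm of the coefficients. For $\Lm\in\Hc$, the pairing $Z_{\Lm}(V)=\langle\Lm,V\rangle_{\Hc}$ is a centered Gaussian variable of variance $\|\Lm\|_{\Hc}^{2}$, and for any Borel set $S$,
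\begin{equation}\label{CM}
  \Pb(S+\Lm)=\int_{S}\exp\bigl(-Z_{\Lm}-\tfrac12\|\Lm\|_{\Hc}^{2}\bigr)\,d\Pb.
\end{equation}
The next lemma allows the direction of a perturbation to depend on the potential.

\begin{lem}\label{lem:select}
Let $\Omega_{z}$, $z\in\Zc$, be countably many disjoint Borel subsets of $C^{3}(\T)$, and let $B_{z}\subset\Omega_{z}$ be Borel. For each $z$ let $\Lm_{z,1},\dots,\Lm_{z,k}$ be linearly independent elements of the unit ball of $\Hc$, and write $t\cdot\Lm_{z}=\sum_{j}t_{j}\Lm_{z,j}$. Let $\ep>0$ and assume that
\[
  V\in B_{z}\ \text{ and }\ V+t\cdot\Lm_{z}\in B_{z}\qquad\text{imply}\qquad\max_{j}|t_{j}|\le\ep.
\]
\begin{enumerate}[label=(\roman*)]
\item If $\Omega_{z}+t\cdot\Lm_{z}\subset\Omega_{z}$ for all $z$ and all $t\in\R^{k}$, then $\Pb(\bigcup_{z}B_{z})\le\ep^{k}$.
\item If this inclusion holds for all $z$ and all $t\in[0,\infty)^{k}$, and $\#\Zc\le e^{n^{2}}$ with $n\ge1$, then
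$\Pb(\bigcup_{z}B_{z})\le C_{k}\bigl((n\ep)^{k}+e^{-n^{2}}\bigr)$, where $C_{k}$ depends only on $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $z$ and write $V=V^{\perp}+t\cdot\Lm_{z}$, where $t\cdot\Lm_{z}$ is the $\Hc$-orthogonal projection of $V$ to the span of the $\Lm_{z,j}$. The Gaussian vector $t$ is independent of $V^{\perp}$. Its covariance is the inverse of the Gram matrix of the $\Lm_{z,j}$, whose determinant is at most $1$. So the density of $t$ is at most $1$. Given $V^{\perp}$, the values of $t$ with $V\in B_{z}$ lie in a cube of side $\ep$, and there are none unless $V^{\perp}\in\Omega_{z}$. The latter event is the same as $V\in\Omega_{z}$. Hence $\Pb(B_{z})\le\ep^{k}\,\Pb(\Omega_{z})$, and we sum over $z$.

(ii) The probability that some $Z_{\Lm_{z,j}}$ exceeds $2n$ is at most $ke^{n^{2}}e^{-2n^{2}}$. It therefore suffices to consider the subsets $B_{z}'\subset B_{z}$ on which $Z_{\Lm_{z,j}}\le2n$ for all $j$. The set $(2\ep\Z)^{k}\cap[0,1/(2n)]^{k}$ has at least $(4n\ep)^{-k}$ elements $t$. The corresponding translates $B_{z}'+t\cdot\Lm_{z}$ are disjoint subsets of $\Omega_{z}$. By \eqref{CM}, each has probability at least $e^{-k-k^{2}}\Pb(B_{z}')$. Hence
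$\Pb(B_{z}')\le e^{k+k^{2}}(4n\ep)^{k}\,\Pb(\Omega_{z})$, and we sum over $z$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Aubry} \emph{$C^{2}$-generic Aubry sets for twist maps}, preprint, arXiv:2612.20138.

\bibitem{BV} R.~Beier and B.~V\"ocking, \emph{Typical properties of winners and losers in discrete optimization}, SIAM J. Comput. 35 (2006), 855--881.

\bibitem{Bogachev} V.~I. Bogachev, \emph{Gaussian measures}, American Mathematical Society, 1998.

\bibitem{BC} C.~Bonatti and S.~Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. 158 (2004), 33--104.

\bibitem{Brooks} R.~Brooks, \emph{A relation between growth and the spectrum of the Laplacian}, Math. Z. 178 (1981), 501--508.

\bibitem{CC} Q.~Chen and C.-Q. Cheng, \emph{Regular dependence of the Peierls barriers with respect to perturbations}, J. Differential Equations 262 (2017), 4700--4723.

\bibitem{CY} C.-Q. Cheng and J.~Yan, \emph{Existence of diffusion orbits in a priori unstable Hamiltonian systems}, J. Differential Geom. 67 (2004), 457--517.

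\bibitem{Forni} G.~Forni, \emph{Analytic destruction of invariant circles}, Ergodic Theory Dynam. Systems 14 (1994), 267--298.

\bibitem{Herman1} M.~R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol.~1}, Ast\'erisque 103--104 (1983).

\bibitem{Herman2} M.~R. Herman, \emph{Sur les courbes invariantes par les diff\'eomorphismes de l'anneau, Vol.~2}, Ast\'erisque 144 (1986).

\bibitem{Kahane} J.-P. Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem{MP} R.~S. MacKay and I.~C. Percival, \emph{Converse KAM: theory and practice}, Comm. Math. Phys. 98 (1985), 469--512.

\bibitem{Mather1} J.~N. Mather, \emph{Non-existence of invariant circles}, Ergodic Theory Dynam. Systems 4 (1984), 301--309.

\bibitem{Mather2} J.~N. Mather, \emph{Destruction of invariant circles}, Ergodic Theory Dynam. Systems 8$^{*}$ (1988), 199--214.

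\bibitem{dMvS} W.~de Melo and S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem{Moser} J.~Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962), 1--20.

\bibitem{MVV} K.~Mulmuley, U.~V. Vazirani, and V.~V. Vazirani, \emph{Matching is as easy as matrix inversion}, Combinatorica 7 (1987), 105--113.

\bibitem{SW} A.~Sorrentino and L.~Wang, \emph{On the destruction of invariant Lagrangian graphs for conformal symplectic twist maps}, arXiv:2504.06773.

\bibitem{Takens} F.~Takens, \emph{A $C^{1}$ counterexample to Moser's twist theorem}, Indag. Math. 33 (1971), 378--386.

\bibitem{Wang1} L.~Wang, \emph{Total destruction of Lagrangian tori}, arXiv:1403.0987.

\bibitem{Wang2} L.~Wang, \emph{Quantitative destruction of invariant circles}, arXiv:2109.08785.

\bibitem{Wegner} F.~Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.

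\end{thebibliography}

\end{document}
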